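\documentclass{amsart}
\usepackage{amsmath,amssymb}

\makeatletter
\@addtoreset{equation}{section}
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\def\BC{{\mathbb{C}}}
\def\BD{{\mathbb{D}}}
\def\BH{{\mathbb{H}}}
\def\BM{{\mathbb{M}}}
\def\BP{{\mathbb{P}}}
\def\BQ{{\mathbb{Q}}}
\def\BZ{{\mathbb{Z}}}
\def\CF{{\mathcal{F}}}
\def\CH{{\mathcal{H}}}
\def\CK{{\mathcal{K}}}
\def\CL{{\mathcal{L}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CO{{\mathcal{O}}}
\def\fF{{\mathfrak{F}}}
\def\fP{{\mathfrak{P}}}
\def\fS{{\mathfrak{S}}}
\def\ft{{\mathfrak{t}}}
\def\ch{\operatorname{ch}}
\def\nch{\overline{\operatorname{ch}}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\Hom{\operatorname{Hom}}
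\def\Ext{\operatorname{Ext}}
\def\spe{\operatorname{sp}}
\def\sHom{{\mathcal{H}om}}
\def\sEnd{{\mathcal{E}nd}}
\def\vir{{\mathrm{vir}}}

\begin{document}

\title[Wheel conditions and Higgs bundles]{\Large{\textbf{Wheel conditions and the cohomology ring of Higgs moduli spaces}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We determine the relations between the tautological generators of the rational cohomology ring of the moduli space of stable Higgs bundles, in every rank and coprime degree. A tautological class is zero precisely when it is zero on the moduli space of stable vector bundles and satisfies certain divisibility conditions, analogous to the wheel conditions of shuffle algebras. \\
\end{abstract}

\section{Introduction}

\noindent Fix a smooth complex projective curve $C$ of genus $g \geq 2$. For coprime $n>0$ and $d$, let $\CM_{n,d}$ be the moduli space of stable Higgs bundles of rank $n$ and degree $d$, which is diffeomorphic to the twisted $GL_n$ character variety of $C$. It contains the moduli space $\CN_{n,d}$ of stable vector bundles. Markman (\cite{Ma}) proved that the tautological classes give a surjection from a free graded-commutative algebra:
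$$
\BD \twoheadrightarrow H^*(\CM_{n,d},\BQ)
$$
We are concerned with its kernel $I_{n,d}$. The corresponding question for $\CN_{n,d}$ is settled: Jeffrey and Kirwan (\cite{JK}) computed all intersection numbers, and Earl and Kirwan (\cite{EK}) found a complete set of relations. For Higgs bundles, Hausel and Thaddeus (\cite{HT}) computed $I_{2,d}$, and to our knowledge the problem has remained open for all $n \geq 3$ (see the survey \cite{Me3}, which also proposes an answer for the punctured sphere). One knows the Betti numbers (\cite{Sch, Me1}), the equality $P=W$ (\cite{MS, HMMS}) and, since very recently, the graded dimension of the pure subring (\cite{SV}). There are also equivariant index formulas (\cite{AGP, HL}), which encode the ring only implicitly. \\

\noindent Let $p \in C$ be a point and $\eta \in H^2(C)$ its class. An element $f \in \BD$ is a polynomial in the K\"unneth components of a Chern character, and we evaluate it on:
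\begin{equation}
\label{eqn:nch}
\nch(E) = \ch(E) \cdot \exp \left( - \frac {c_1(E_p) + \eta \deg E}{\rk E} \right)
\end{equation}
where $E$ is a family of bundles on $C$. Given families $E', E''$ of ranks $n'+n''=n$ and formal variables $u,y$, we consider:
\begin{align}
&\spe_{n',n''}(f) = f \left( \nch(E') e^{\frac {n''}n (u+y\eta)} + \nch(E'') e^{-\frac {n'}n (u+y\eta)} \right) \label{eqn:sp} \\
&\zeta_{n',n''}(u) = \prod_{a=1}^{n'} \prod_{b=1}^{n''} (u+z'_a - z''_b) \label{eqn:zeta}
\end{align}
where $z'_a$ and $z''_b$ are the Chern roots of $E'_p$ and $E''_p$, each shifted to have sum 0. \\

\begin{theorem}
\label{thm:main}
An element $f \in \BD$ vanishes in $H^*(\CM_{n,d})$ if and only if:
\begin{enumerate}
\item[(a)] it vanishes in $H^*(\CN_{n,d})$, and
\item[(b)] whenever $n=n'+n''$ with $n',n''>0$, the polynomial $\spe_{n',n''}(f)$ is divisible by $\zeta_{n',n''}(u)^{2g-2}$ in the ring $H^*(\CM_{n',1} \times \CM_{n'',1})[u,y]$.
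\end{enumerate}
\end{theorem}

\text{} \\
We call (b) the \underline{wheel conditions}. They involve only lower ranks, so the theorem can be iterated until no Higgs moduli spaces are left. The outcome is as follows. \\

\begin{corollary}
\label{cor:main}
An element $f \in \BD$ vanishes in $H^*(\CM_{n,d})$ if and only if, for every composition $n=n_1+...+n_k$, the rational function:
\begin{equation}
\label{eqn:rational}
\frac {f \left( \sum_{i=1}^k \nch(E_i) e^{u_i+y_i\eta} \right)}{\prod_{i<j} \zeta_{n_i,n_j}(u_i-u_j)^{2g-2}} \qquad \text{where } \sum n_iu_i = \sum n_iy_i = 0
\end{equation}
with coefficients in $H^*(\CN_{n_1,1} \times ... \times \CN_{n_k,1})[y_1,...,y_k]$, has no totally polar part in the sense of Subsection \ref{sub:trees}. \\
\end{corollary}

\noindent Together with \cite{JK}, this describes $I_{n,d}$ in each degree by finitely many explicit linear equations. Thus we present the ideal as a kernel, rather than by a list of generators. We do not treat punctured curves. \\

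\noindent The strategy has parallels in Negu\c{t}'s study (\cite{Ne}) of the shuffle algebras of Feigin and Odesskii (\cite{FO}). There, wheel conditions force the specializations of a shuffle element to be divisible by explicit linear factors. An element is shown to be zero by testing its iterated coproduct against explicit functionals, and pairings with products are controlled by comparing slopes. For us, \eqref{eqn:sp} is both the specialization and the coproduct, and the products are cycles of filtered Higgs bundles. We show that these cycles span the homology of $\CM_{n,d}$. We then raise the slope of the first step of the filtration until the cycle becomes empty. The wheel conditions are exactly what keeps the pairing with $f$ constant along the way. \\

\noindent Several geometric ingredients also have precedents. Our cycles are products in the cohomological Hall algebra of Sala and Schiffmann, and Proposition \ref{prop:span} is a version of their generation theorem (\cite{SS}). Its proof uses Simpson's destabilizing modifications (\cite{Si2}). Wall-crossing towards an empty chamber was used for chains in \cite{GHS}, and unions of graphs of one-forms appear as spectral curves in \cite{dCHM}. We use the master space of Thaddeus (\cite{Th}), with an auxiliary flag in the manner of Mochizuki (\cite{Mo}), and the residues that arise are instances of Joyce's Lie bracket (\cite{J}). The extra puncture and the Hecke modifications in Proposition \ref{prop:universal} follow \cite{Me2, HMMS}. Finally, \eqref{eqn:rational} resembles the abelianization of hyperk\"ahler quotients in \cite{HP}. \\

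\section{Higgs Bundles}
\label{sec:higgs}

\subsection{}\label{sub:basics}

Homology and cohomology have rational coefficients, and $K$ is the canonical bundle of $C$. A \underline{Higgs bundle} is a vector bundle $E$ with a map $\phi : E \rightarrow E \otimes K$. It is \underline{stable} if every proper non-zero $\phi$--invariant subsheaf has smaller slope. An object of any kind is \underline{simple} if its only endomorphisms are scalars. All our moduli stacks are rigidified, i.e. the scalar automorphisms are divided out. \\

\noindent For coprime $n$ and $d$, the variety $\CM_{n,d}$ is smooth and carries a universal family. The Hitchin map, which takes the characteristic polynomial of $\phi$, is proper, and this remains true if $K$ is replaced by $K(p)$ (\cite{Hi, Ni}). Scaling $\phi$ contracts the Hitchin base to 0. Hence the projective variety:
$$
\Lambda_{n,d} = \{ \phi \text{ nilpotent} \} \subset \CM_{n,d}
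$$
has the same homology and cohomology as $\CM_{n,d}$. \\

\noindent For flat families $A,B$ of sheaves on $C$, let $[A,B]$ denote the $K$--theory class of $R\Hom_C(A,B)$ on the base. Serre duality and Grothendieck--Riemann--Roch give:
\begin{align}
&[A,B]^\vee = -[B,A \otimes K] \label{eqn:serre} \\
&\ch \Big( [A,B \otimes K] - [A,B] \Big) = (2g-2) \ch \Hom(A_p,B_p) \label{eqn:grr}
\end{align}
the latter for vector bundles. The Ext groups between two Higgs bundles are the hypercohomology groups of $\sHom(A,B) \rightarrow \sHom(A,B) \otimes K$, and $\Ext^2(A,B)$ is dual to $\Hom(B,A)$ (\cite{BR}). \\

\subsection{}\label{sub:taut}

The \underline{tautological algebra} $\BD$ is the free graded-commutative algebra on symbols $t_k(\gamma)$ of degree $2k-2+\deg \gamma$, where $k \geq 1$, which are linear in $\gamma \in H^*(C)$. Given a space $X$ and $\kappa = \sum \kappa_k$ with $\kappa_k \in H^{2k}(X \times C)$, we define $f(\kappa) \in H^*(X)$ by substituting $\int_C \kappa_k \gamma$ for $t_k(\gamma)$. For a family of bundles $E$, we abbreviate:
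$$
f(E) = f(\nch(E))
$$
The class \eqref{eqn:nch} is unchanged if $E$ is tensored with a line bundle on $X$ or on $C$. It is defined on rigidified stacks, because $E^{\otimes \rk E} \otimes \det E_p^{-1}$ descends to them. Markman's theorem (\cite{Ma}) says that $f \mapsto f(E)$ maps $\BD$ onto $H^*(\CM_{n,d})$.\footnote{The theorem is stated for $\ch(E)$, where $E$ is any universal bundle. Choose integers $a,b$ with $a\chi(E)+bn=1$, and twist $E$ so that $\det R\Gamma(E)^a \otimes \det E_p^b$ is trivial. Then Grothendieck--Riemann--Roch expresses $c_1(E_p)$ in terms of $\nch(E)$.} \\

\subsection{}\label{sub:flags}

Consider a triple $(E,\phi,F)$, where $(E,\phi)$ is a Higgs bundle of rank $n$ and $F$ is an arbitrary full flag $F_1 \subset ... \subset F_n = E_p$. Its endomorphisms are required to commute with $\phi$ and preserve $F$. On any family of triples, we set:
$$
L_a = F_a/F_{a-1}, \qquad z_a = c_1(L_a) - \frac {c_1(E_p)}n, \qquad \Delta = \prod_{a<b} (z_a-z_b)
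$$
The next result says that relations persist well beyond the stable locus. Its proof is in the Appendix. \\

\begin{proposition}
\label{prop:universal}
If $f \in I_{n,d}$, then $\Delta \cdot f(E) = 0$ on every finite type family of simple triples $(E,\phi,F)$ of rank $n$ and arbitrary degree. \\
\end{proposition}

\begin{corollary}
\label{cor:universal}
If $f \in I_{n,d}$, then $f(E) = 0$ on every finite type family of simple Higgs bundles of rank $n$ and arbitrary degree. In particular, $I_n := I_{n,d}$ is the same for all $d$ coprime to $n$. \\
\end{corollary}

\begin{proof}
Apply the Proposition to the bundle of full flags in $E_p$, and note that $\Delta$ integrates to $\pm n!$ over its fibers.
\end{proof}

\noindent The independence of $d$ is known, see \cite{dCMSZ}. \\

\section{The Wheel Conditions}
\label{sec:wheel}

\subsection{}\label{sub:necessary}

Formulas \eqref{eqn:sp} and \eqref{eqn:zeta} define elements of $(\BD \otimes \BD)[u,y]$, which are homogeneous for homogeneous $f$ if $\deg u = 2$ and $\deg y = 0$. By the K\"unneth formula, condition (b) says that:
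\begin{equation}
\label{eqn:wheel}
\spe_{n',n''}(f) \in \left( \zeta_{n',n''}^{2g-2}, \ I_{n'} \otimes 1, \ 1 \otimes I_{n''} \right) \subset (\BD \otimes \BD)[u,y]
\end{equation}
If $E$ is an extension of $E''$ by $E'$, then \eqref{eqn:nch} shows that:
\begin{equation}
\label{eqn:extension}
f(E) = \spe_{n',n''}(f) \quad \text{at} \quad u = \frac {c_1(E'_p)}{n'} - \frac {c_1(E''_p)}{n''}, \quad y = \frac {\deg E'}{n'} - \frac {\deg E''}{n''}
\end{equation}
For this value of $u$, the Euler class of $\Hom(E''_p,E'_p)$ is $\zeta_{n',n''}(u)$. \\

\begin{proposition}
\label{prop:necessary}
Every $f \in I_n$ satisfies the wheel conditions. \\
\end{proposition}

\begin{proof}
Fix an integer $m$ and a non-zero one-form $\omega$. Over $B = \Lambda_{n',1} \times \Lambda_{n'',1}$, consider the families of simple Higgs bundles:
$$
A' = (E'(mp),\phi'), \qquad A'' = (E'',\phi''+\omega)
$$
Their eigenvalues are $0$ and $\omega$, so there are no non-zero maps between them in either direction. Hence $V = \Ext^1(A'',A')$ is a vector bundle on $B$, whose Chern character is given by \eqref{eqn:grr}. On $\BP(V)$ we have the universal non-split extension:
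$$
0 \rightarrow A' \otimes \CO(1) \rightarrow A \rightarrow A'' \rightarrow 0
$$
An endomorphism of a member of this family preserves $A'$. It acts on $A'$ and $A''$ by scalars, which agree because the extension does not split. As $\Hom(A'',A')=0$, it is a scalar. So Corollary \ref{cor:universal} gives $f(A)=0$. On the other hand:
$$
H^*(\BP(V)) = H^*(B)[u] \Big/ \left( \zeta_{n',n''}(u)^{2g-2} \right)
$$
with $u$ as in \eqref{eqn:extension}. Therefore, the remainder of $\spe_{n',n''}(f)$ upon division by the monic polynomial $\zeta_{n',n''}^{2g-2}$ vanishes at $y = m + \frac 1{n'} - \frac 1{n''}$. This remainder is a polynomial in $y$ and $m$ is arbitrary, so it is zero.
\end{proof}

\subsection{}\label{sub:filtered}

For the converse, we need enough cycles. A \underline{type} is a sequence:
$$
\nu = \Big( (n_1,d_1),...,(n_k,d_k) \Big) \qquad \text{with } n_i>0, \ \sum n_i = n, \ \sum d_i = d
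$$
Let $\fP_\nu$ be the stack of vector bundles with a chain of subsheaves:
$$
0 = E_0 \subset E_1 \subset ... \subset E_k = E
$$
such that $Q_i = E_i/E_{i-1}$ has rank $n_i$ and degree $d_i$. The $Q_i$ are flat in families, but may have torsion. This stack is smooth, because its deformation complex $\bigoplus \sEnd(E_i) \rightarrow \bigoplus \sHom(E_{i-1},E_i)$ is generically surjective on $C$, and so has $\BH^2=0$. Given one-forms $\omega = (\omega_1,...,\omega_k)$, let $\fF_\nu(\omega)$ be the stack of \underline{filtered Higgs bundles}, namely points of $\fP_\nu$ with a Higgs field such that:
$$
(\phi - \omega_i) E_i \subset E_{i-1} \otimes K \qquad \forall i
$$
Forgetting the filtration is a projective morphism, since Quot schemes are projective. In terms of $\psi_i = (\phi-\omega_i)|_{E_i}$, a point of $\fF_\nu(\omega)$ over $\fP_\nu$ is a solution of the affine-linear equations $\psi_i|_{E_{i-1}} - \psi_{i-1} = \omega_{i-1}-\omega_i$. Their linear part is the complex:
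$$
\CK = \left[ \bigoplus_i \sHom(E_i,E_{i-1} \otimes K) \longrightarrow \bigoplus_i \sHom(E_{i-1},E_{i-1} \otimes K) \right]
$$
which is again generically surjective. So $R\Gamma(\CK)$ has amplitude $[0,1]$, and the derived stack of solutions is quasi-smooth over $\fP_\nu \times H^0(K)^k$. Up to the trivial summand which comes from rigidification, its tangent complex for fixed $\omega$ has class:
\begin{equation}
\label{eqn:tangent}
- \sum_{i \leq j} [Q_j,Q_i] + \sum_{i<j} [Q_j,Q_i \otimes K]
\end{equation}
Thus every Deligne--Mumford stack which is smooth over $\fF_\nu(\omega)$ has a virtual class (\cite{BF}). A \underline{tautological class} on $\fF_\nu(\omega)$ will mean a polynomial in the K\"unneth components of $\ch(Q_i)e^{-c_1(E_p)/n}$, for $1 \leq i \leq k$. \\

\noindent Let $\CF_\nu \subset \fF_\nu(0)$ be the open locus where $(E,\phi)$ is stable. It is projective, and comes with a map $\pi : \CF_\nu \rightarrow \Lambda_{n,d}$. If $k=1$, then $\CF_\nu = \CN_{n,d}$. We refer to the Appendix for the proof of the following statement. \\

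\begin{proposition}
\label{prop:span}
The classes $\pi_*(\tau \cap [\CF_\nu]^\vir)$, for all types $\nu$ and all tautological classes $\tau$, span $H_*(\CM_{n,d})$. \\
\end{proposition}

\begin{proof} \emph{of Theorem \ref{thm:main}:} Condition (a) is clearly necessary, and (b) is necessary by Proposition \ref{prop:necessary}. Conversely, assume (a) and (b). By Proposition \ref{prop:span}, it suffices to show that $f(E)\tau$ integrates to 0 over every $[\CF_\nu]^\vir$. For $k=1$, this follows from (a). For $k \geq 2$, it is the content of Proposition \ref{prop:vanish} below, whose proof takes up Subsections \ref{sub:slope} and \ref{sub:master}.
\end{proof}

\begin{proposition}
\label{prop:vanish}
If $f$ satisfies the wheel conditions and $\nu$ has length $k \geq 2$, then for every tautological class $\tau$ we have:
$$
\int_{[\CF_\nu]^\vir} f(E) \tau = 0
$$
\end{proposition}

\subsection{}\label{sub:slope}

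We may assume that $f$ and $\tau$ are homogeneous, and that their degrees add up to the real virtual dimension. Choose pairwise distinct one-forms $\omega_1,...,\omega_k$. The stable loci in $\fF_\nu(x\omega)$, for $x \in \BC$, form a proper family because the Hitchin map is proper. By deformation invariance of virtual classes, we may therefore compute the integral on the stable locus of:
$$
\fF := \fF_\nu(\omega)
$$
The advantage is that there is now a slope to be varied. Let $\fS$ be the stack of Higgs bundles of rank $n$ and degree $d$ with $\prod_i (\phi - \omega_i) = 0$, in which the eigenvalue $\omega_i$ has generic multiplicity $n_i$. We have a projective morphism $\fF \rightarrow \fS$. For an invariant subsheaf or subquotient $G$ of $E$, let $r_i(G)$ be the generic multiplicity of $\omega_i$ in $G$, and consider the additive functions:
\begin{equation}
\label{eqn:delta}
\delta(G) = n \deg G - d \rk G, \qquad \qquad \rho(G) = n \, r_1(G) - n_1 \rk G
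\end{equation}
For $\sigma \in \BQ$, we call $E$ \underline{$\sigma$--semistable} if all invariant subsheaves satisfy:
\begin{equation}
\label{eqn:semistable}
\delta(G) + \sigma \rho(G) \leq 0
\end{equation}
Points of $\fS$ are pure sheaves on the union $\Sigma$ of the graphs of the $\omega_i$, which is a projective curve. After tensoring with $\CO(mp)$ for $m \gg 0$, inequality \eqref{eqn:semistable} reads $\chi(G) \leq \sum c_i r_i(G)$ for certain positive rational numbers $c_i$. This is the usual semistability for a polarization of $\Sigma$ whose degrees are proportional to the $c_i$. By \cite{Si1}, the $\sigma$--semistable locus of $\fS$ is thus of the form $[R/\Gamma]$, where $\Gamma$ is a projective linear group and $R$ has a projective good quotient. \\

\noindent If $0 < \rk G < n$, then $\delta(G) \neq 0$ because $n$ and $d$ are coprime. So equality in \eqref{eqn:semistable} for such a $G$ requires $\rho(G) \neq 0$ and $\sigma = -\delta(G)/\rho(G)$. Since $|\rho(G)| \leq n^2$, this can only happen for $\sigma$ in a discrete set of \underline{critical values}, which does not contain 0. For non-critical $\sigma$, the semistable locus $\CF^\sigma \subset \fF$ is projective, and we set:
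$$
J(\sigma) = \int_{[\CF^\sigma]^\vir} f(E) \tau
$$
This function is constant between consecutive critical values, and we need to show that $J(0)=0$. As $k \geq 2$, we have $\rho(E_1) = n_1(n-n_1) > 0$, while $\delta(E_1)$ is fixed by the type. Hence $E_1$ violates \eqref{eqn:semistable} for $\sigma \gg 0$, and then $J(\sigma)=0$. It remains to prove that $J$ does not jump at a critical value $\sigma$. \\

\subsection{}\label{sub:master}

Let $[R/\Gamma]$ be the semistable locus at this critical value, and let $\tilde{R} \rightarrow R$ be the bundle of full flags $F$ in $E_p$. Call an invariant subbundle $G$ \underline{critical} if it gives equality in \eqref{eqn:semistable}. Any subbundle has a set of \underline{labels}:
$$
S(G) = \{a \ | \ G_p \cap F_a \neq G_p \cap F_{a-1} \} \subset \{1,...,n\}
$$
and the labels of a subquotient $G'/G$ are $S(G') \backslash S(G)$. Choose rational numbers $w_1 > ... > w_n$ with $\sum w_a = 0$ and $\sum |w_a| < 1$, and write $w(S) = \sum_{a \in S} w_a$. For a generic choice, we have:
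\begin{equation}
\label{eqn:generic}
\rho' w(S) \neq \rho \, w(S')
\end{equation}
for all non-zero integers $\rho,\rho'$ of absolute value $\leq n^2$, and all disjoint non-empty sets $S,S'$ whose union is not $\{1,...,n\}$. Pick a point $q \in C$ where the $\omega_i$ take distinct values, and let $E_q^1 \subset E_q$ be the eigenspace of $\omega_1$. For $s \in [-1,1] \cap \BQ$, the $\BQ$--line bundle:
$$
\CL_s = \bigotimes_{a=1}^n L_a^{-w_a} \otimes \Big( (\det E_q^1)^n \otimes (\det E_q)^{-n_1} \Big)^{-s}
$$
on $\tilde{R}$ is $\Gamma$--equivariant and ample over $R$. We apply geometric invariant theory relative to the projective variety $R/\!/\Gamma$. One-parameter subgroups with a limit in $R$ correspond to filtrations by critical subbundles. So by the relative Hilbert--Mumford criterion (\cite{GHH}), a triple $(E,\phi,F)$ is $\CL_s$--semistable if and only if:
\begin{equation}
\label{eqn:hm}
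s \rho(G) + w(S(G)) \leq 0 \qquad \text{for all critical } G
\end{equation}
A proper non-zero critical $G$ has $|\rho(G)| \geq 1$. Hence for $s = \pm 1$, condition \eqref{eqn:hm} says that $(E,\phi)$ is stable for the parameter $\sigma \pm \varepsilon$, with $F$ arbitrary. \\

\noindent For any $s$, the Jordan--H\"older factors of a strictly semistable triple satisfy $\rho \neq 0$ and $s\rho + w(S) = 0$. By \eqref{eqn:generic}, there are exactly two of them. They are simple, and they admit no non-zero maps to each other, since they are stable of the same slope with different labels. So an $\CL_s$--semistable triple is either simple, or a direct sum:
\begin{equation}
\label{eqn:split}
(E,\phi,F) = (E',\phi',F') \oplus (E'',\phi'',F'')
\end{equation}
of two simple triples. In the latter case its stabilizer is $\BC^*$, which acts non-trivially on $\CL_1 \otimes \CL_{-1}^{-1}$ because $\rho(E') \neq 0$. \\

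\noindent After clearing denominators, form the $\BP^1$--bundle $\BP(\CL_{-1} \oplus \CL_1)$ over $\tilde{R}$, linearized by $\CO(1)$ as in \cite{Th}. Sections of powers of $\CO(1)$ are sums of sections of powers of the $\CL_s$. Hence every semistable point lies over a triple which is $\CL_s$--semistable for some $s$, with $s=\pm 1$ on the two distinguished sections. By the previous paragraph, all semistable points have finite stabilizers, so the quotient of the semistable locus by $\Gamma$ is a proper Deligne--Mumford stack. Let $\BM$ be its fiber product with $\fF$ over $\fS$. Then $\BM$ is proper and Deligne--Mumford, and it is smooth over $\fF$. \\

\noindent Rescaling $\CL_1$ gives an action of $\BC^*$ on $\BM$, whose equivariant parameter we denote by $t$. The fixed locus consists of:
\begin{itemize}
\item the full flag bundles over $\CF^{\sigma+\varepsilon}$ and $\CF^{\sigma-\varepsilon}$, whose normal bundles are line bundles of opposite weights $\pm 1$;
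\item components $Z$ on which \eqref{eqn:split} holds and $E_i = E_i' \oplus E_i''$ for all $i$.
\end{itemize}
The equivariant class $c = \Delta f(E) \tau$ has degree two less than the real virtual dimension of $\BM$, so it integrates to 0. The virtual localization formula (\cite{GP, CKL}) then reads:
\begin{equation}
\label{eqn:localization}
\pm \frac {n!}t \Big( J(\sigma+\varepsilon) - J(\sigma-\varepsilon) \Big) + \sum_Z \int_{[Z]^\vir} \frac {c|_Z}{e(N_Z)} = 0
\end{equation}
where $N_Z$ is the moving part of the tangent complex. Proposition \ref{prop:vanish} follows from \eqref{eqn:localization} and the next Lemma. \\

\begin{lemma}
\label{lem:regular}
For every $Z$, the class $c|_Z/e(N_Z)$ is a polynomial in $t$. \\
\end{lemma}

\begin{proof}
Let $n',n''$ be the ranks of $E',E''$, let $u$ be as in \eqref{eqn:extension}, and write $\zeta = \zeta_{n',n''}(u)$. The torus acts on $Z$ through the stabilizer of \eqref{eqn:split}. So $u$ is a non-zero multiple of $t$ plus a nilpotent class, and $\zeta$ becomes invertible when $t$ is inverted. The moving part of \eqref{eqn:tangent} is $N_+ + N_-$, where:
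$$
N_+ = - \sum_{i \leq j} [Q''_j,Q'_i] + \sum_{i<j} [Q''_j,Q'_i \otimes K]
$$
and $N_-$ is obtained by interchanging $Q'$ and $Q''$. By \eqref{eqn:serre}, we have:
$$
N_-^\vee = \sum_{i \geq j} [Q''_j,Q'_i \otimes K] - \sum_{i>j} [Q''_j,Q'_i]
$$
Hence $N_+ + N_-^\vee = [E'',E' \otimes K] - [E'',E']$, which no longer depends on the filtration. Dualizing changes an Euler class only by a sign, so \eqref{eqn:grr} gives:
$$
e(N_+ + N_-) = \pm \zeta^{2g-2}
$$
The tangent space to the flag variety contributes one moving line for each pair of labels $a \in S(E')$, $b \in S(E'')$, and thus a factor $\pm \zeta$. The tangent line to $\BP^1$ is trivialized by the action, so it is not moving. Therefore $e(N_Z) = \pm \zeta^{2g-1}$. We also have $\Delta = \pm \Delta' \Delta'' \zeta$, where $\Delta',\Delta''$ refer to the two summands. By \eqref{eqn:extension}:
$$
\frac {c|_Z}{e(N_Z)} = \pm \tau \cdot \frac {\Delta' \Delta'' \spe_{n',n''}(f)}{\zeta^{2g-2}}
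$$
Both summands in \eqref{eqn:split} are simple. Proposition \ref{prop:universal}, applied over $[Z/\BC^*]$, shows that $\Delta'$ annihilates the image of $I_{n'}$ and $\Delta''$ annihilates the image of $I_{n''}$. Then \eqref{eqn:wheel} implies that the numerator is a multiple of $\zeta^{2g-2}$ in $H^*(Z)[t]$.
\end{proof}

\subsection{}\label{sub:trees}

Let us make Corollary \ref{cor:main} precise. Consider a rooted binary tree with leaves $1,...,k$. For an internal vertex $v$, let $u_v$ be the average of the $u_i$ over its left branch minus the average over its right branch, where $u_i$ has weight $n_i$. The $u_v$ are coordinates on the hyperplane $\sum n_iu_i = 0$. Expand each factor $\zeta_{n_i,n_j}(u_i-u_j)^{-1}$ in negative powers of $u_v$, where $v$ is the vertex at which the paths from $i$ and $j$ to the root meet. We say that \eqref{eqn:rational} has \underline{no totally polar part} if, for every tree, the resulting series contains no monomial in which all the $u_v$ have negative exponents. For $k=1$, this means that $f$ vanishes on $\CN_{n,1}$. \\

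\begin{proof} \emph{of Corollary \ref{cor:main}:} By Corollary \ref{cor:universal}, we may take $d=1$, and we argue by induction on $n$. The case $k=1$ is condition (a). Since $\zeta_{n',n''}$ is monic, condition (b) says that the coefficients of all negative powers of $u$ in the expansion of $\spe_{n',n''}(f)/\zeta_{n',n''}^{2g-2}$ at $u=\infty$ lie in $(I_{n'} \otimes \BD + \BD \otimes I_{n''})[y]$. By induction, $I_{n'}$ and $I_{n''}$ are the common kernels of the linear maps which extract the totally polar coefficients. So $I_{n'} \otimes \BD + \BD \otimes I_{n''}$ is the common kernel of the tensor products of these maps. Applying the tensor product attached to two trees turns $\zeta_{n',n''}$ into the product of the $\zeta_{n_i,n_j}(u_i-u_j)$, with $i$ a leaf of the first tree and $j$ a leaf of the second. We thus obtain exactly the condition for the tree which joins the two at a new root, whose variable is $u$.
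\end{proof}

\subsection{}\label{sub:example}

As an illustration, take $n=2$ and define classes by:
$$
c_1(E)^2 - 4c_2(E) = \beta + \psi + 2\alpha\eta
$$
where $\psi \in H^3(\CM_{2,d}) \otimes H^1(C)$. Let $\vartheta \in H^1(\text{Jac}) \otimes H^1(C)$ be the Poincar\'e class, so that $\vartheta^2 = -2\Theta\eta$ for the theta divisor $\Theta$. Up to pull-back along the difference map of the Jacobian, $\spe_{1,1}$ sends the class above to $(u+\vartheta+y\eta)^2$, that is:
$$
\alpha \mapsto uy - \Theta, \qquad \beta \mapsto u^2, \qquad \psi \mapsto 2u\vartheta
$$
Hence a polynomial in these classes vanishes on $\CM_{2,d}$ if and only if it vanishes on $\CN_{2,d}$ and its image is divisible by $u^{2g-2}$. For $g=2$, the image modulo $u^2$ has the basis $1,\alpha,\alpha^2,\alpha^3,\psi_j,\alpha\psi_j$, where $1 \leq j \leq 4$. Restriction to $\CN_{2,d}$ detects the two further classes $\beta$ and $\alpha\beta$. The subring generated by $\alpha,\beta,\psi_j$ thus has Poincar\'e polynomial $1+x^2+4x^3+2x^4+4x^5+2x^6$, in agreement with \cite{HT}. \\

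\section{Appendix}
\label{sec:app}

\begin{proof} \emph{of Proposition \ref{prop:universal}:} We allow the Higgs field to have a pole. Consider triples $(E,\phi,F)$ with $\phi : E \rightarrow E \otimes K(p)$, whose residue preserves $F$. The eigenvalues $\xi_a$ of the residue on the lines $L_a$ give a point of:
$$
\ft = \left\{ \xi \in \BC^n \ \Big | \ \sum \xi_a = 0 \right\}
$$
Let $\CH_e$ be the stack of simple triples of this kind of degree $e$, and let $\CH_{e,\xi}$ be its fiber over $\xi$. The triples in the statement belong to $\CH_{e,0}$. \\

\noindent The map $\CH_e \rightarrow \ft$ is smooth. Indeed, its deformation complex goes from the endomorphisms which preserve $F$, to the $K(p)$--valued endomorphisms whose residue sends each $F_a$ to $F_{a-1}$. This complex is self-dual, so for a simple triple the trace identifies $\BH^2$ with $H^1(K)$. The trace of an obstruction is the obstruction to deforming $(\det E, \text{tr } \phi)$, which vanishes since $\sum \xi_a = 0$. \\

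\noindent Call $\xi$ \underline{generic} if its entries are distinct and no proper non-empty subset of them has sum 0. In this case, the residue theorem shows that there are no proper non-zero invariant subbundles, so all triples with eigenvalues $\xi$ are simple and stable. We will prove that $c = \Delta f(E)$ vanishes in three steps. \\

\noindent \emph{Step 1: $c=0$ on $\CH_{d,\xi}$ for generic $\xi$.} Let $Y$ be the variety of triples of degree $d$, with arbitrary $\xi$, such that $(E,\phi)$ is stable. It contains $\CH_{d,\xi}$ for generic $\xi$. It is closed in a flag bundle over the moduli space of stable $K(p)$--valued Higgs bundles, so its Hitchin map is proper. Hence $Y$ has the same cohomology as the locus $Y_0$ where $\phi$ is nilpotent. On $Y_0$, the residue is a section of the bundle of strictly upper triangular endomorphisms of $E_p$, whose Euler class is $\Delta$. Thus $\Delta$ is supported on the zero locus of this section. The zero locus maps to $\CM_{n,d}$, so $f(E)$ vanishes on it, and hence on a neighborhood of it. Therefore $c=0$ on $Y_0$, and so on $Y$. \\

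\noindent \emph{Step 2: $c=0$ on $\CH_{e,\xi}$ for generic $\xi$ and all $e$.} Now $E_p = \bigoplus L_a$ is the eigenspace decomposition of the residue. Replacing $E$ by the kernel of $E \rightarrow L_a$ gives an isomorphism $\CH_{e,\xi} \cong \CH_{e-1,\xi}$. It preserves all the classes $z_b$, and it changes $\nch(E)$ by:
\begin{equation}
\label{eqn:hecke}
\eta \left( \frac 1n \sum_{b=1}^n e^{z_b} - e^{z_a} \right)
\end{equation}
For $m \in \BQ^n$ with $\sum m_a = 0$, consider:
$$
P(m) = \Delta \cdot f \left( \nch(E) + \eta \sum_{a=1}^n m_a e^{z_a} \right) \in H^*(\CH_{d,\xi})
$$
which is a polynomial in $m$. If $m$ is integral, then $P(m)$ is the pull-back of $P(0)$ under a composition of the above isomorphisms and their inverses. So it vanishes by Step 1, and hence $P$ is identically zero. By \eqref{eqn:hecke}, the class $c$ on $\CH_{e,\xi}$ corresponds to one of the classes $P(m)$. \\

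\noindent \emph{Step 3: $c=0$ on finite type open substacks of $\CH_{e,0}$.} For $n=1$, the point $\xi=0$ is already generic. Otherwise, fix a generic $\xi$ and a bound on the Harder--Narasimhan polygon of $E$. Let $X$ be the part of $\CH_e$ over the line $\BC\xi$ which obeys this bound. It is smooth of finite type, and its fiber $i : X_0 \hookrightarrow X$ over 0 is a smooth divisor with trivial normal bundle. Rescaling $\phi$ identifies $X \backslash X_0$ with $X_\xi \times \BC^*$. As $c$ depends only on $(E,F)$, Step 2 shows that it vanishes on $X \backslash X_0$. The Gysin sequence then gives $c = i_*b$ for some $b$, and so $i^*c = i^*i_*b = 0$. \\
\end{proof}

\noindent For the proof of Proposition \ref{prop:span}, we need a canonical filtration. Let $(E,\phi)$ be a point of $\Lambda = \Lambda_{n,d}$. A \underline{lowering filtration} is an increasing sequence of subsheaves $(E_i)_{i \in \BZ}$, equal to 0 for $i \ll 0$ and to $E$ for $i \gg 0$, with $\phi(E_i) \subset E_{i-1} \otimes K$. Its associated graded $\gr E = \bigoplus Q_i$ has a Higgs field of degree $-1$. With $\delta$ as in \eqref{eqn:delta}, we set:
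$$
h(E_\bullet) = \sum_{i \in \BZ} \delta(E_i)
$$
Every term is $\leq 0$ by stability. Lowering filtrations exist since $\phi$ is nilpotent, so $h$ attains a maximum. \\

\begin{lemma}
\label{lem:canonical}
A lowering filtration maximizes $h$ if and only if $\gr E$ is a stable Higgs bundle. Such a filtration is unique up to a shift of indices. \\
\end{lemma}

\begin{proof}
Suppose $\gr E$ is not a stable Higgs bundle. Let $G$ be its torsion subsheaf if this is non-zero, and its maximal destabilizing subsheaf otherwise. Then $G$ is invariant, $\delta(G)>0$, and $G = \bigoplus G_i$ is graded because it is canonical. The preimages of the $G_{i+1} \subset Q_{i+1}$ in $E_{i+1}$ form a new lowering filtration, for which $h$ has increased by $\delta(G)$. \\

\noindent Conversely, suppose $\gr E$ is stable, and let $E'_\bullet$ be any lowering filtration. Let $Q_{ij} \subset Q_i$ be the image of $E'_j \cap E_i$. For every integer $s$, the subsheaf:
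$$
G^s = \bigoplus_i Q_{i,i+s} \subset \gr E
$$
is invariant. The numbers $b_{ij} = \delta(Q_{ij}/Q_{i,j-1})$ have sum 0, and summation by parts gives:
$$
h(E_\bullet) = -\sum_{i,j} i b_{ij}, \qquad h(E'_\bullet) = -\sum_{i,j} j b_{ij}, \qquad \sum_s \delta(G^s) = -\sum_{i,j} (j-i) b_{ij}
$$
Hence $h(E'_\bullet) - h(E_\bullet) = \sum_s \delta(G^s) \leq 0$. If equality holds, then every $G^s$ is $0$ or $\gr E$. Letting $s$ be the first index with $G^s = \gr E$, we conclude that $E'_{i+s} = E_i$ for all $i$.
\end{proof}

\begin{proof} \emph{of Proposition \ref{prop:span}:} A stable Higgs bundle is indecomposable, so the non-zero $Q_i$ in a canonical filtration are vector bundles with consecutive indices. Thus the canonical filtration has a type $\nu$, and $h$ depends only on this type. Let $\Lambda_m \subset \Lambda$ be the locus where the maximum of $h$ is $\geq -m$. It is the union of the images of the finitely many non-empty $\CF_\nu$ with $h(\nu) \geq -m$. So the $\Lambda_m$ are closed, and $\Lambda_m = \Lambda$ for $m \gg 0$. \\

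\noindent Let $\CF^\circ_\nu \subset \CF_\nu$ be the open subset where $\gr E$ is stable. By Lemma \ref{lem:canonical}, if $h(\nu)=-m$, then $\CF_\nu^\circ$ is the preimage of $\Lambda_m \backslash \Lambda_{m-1}$. Moreover, the map:
$$
\bigsqcup_{h(\nu)=-m} \CF^\circ_\nu \longrightarrow \Lambda_m \backslash \Lambda_{m-1}
$$
is proper and bijective, hence a homeomorphism. We obtain exact sequences:
$$
H_*(\Lambda_{m-1}) \longrightarrow H_*(\Lambda_m) \longrightarrow \bigoplus_{h(\nu)=-m} H_*^{BM}(\CF^\circ_\nu)
$$
By induction on $m$, it suffices to prove that the classes $\tau \cap [\CF_\nu^\circ]^\vir$ span the Borel--Moore homology of $\CF^\circ_\nu$. By Poincar\'e duality, this follows once we know that the obstruction spaces vanish on $\CF_\nu^\circ$, and that $H^*(\CF_\nu^\circ)$ consists of tautological classes. \\

\noindent Rescaling $\phi$ by $x \in \BC^*$ acts on $\CF^\circ_\nu$. The Rees construction extends this action to $x = \infty$, where it sends $E$ to $\gr E$. This is a deformation retraction of $\CF_\nu^\circ$ onto the locus $Z_\nu$ of stable graded Higgs bundles of type $\nu$. At a point of $Z_\nu$, the obstruction space is:
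$$
\BH^2 \Big( \sEnd_{\leq 0}(E) \rightarrow \sEnd_{\leq -1}(E) \otimes K \Big)
$$
where the subscripts refer to the grading. This is a direct summand of the space $\Ext^2(E,E)$ of the Higgs bundle, on which the trace is injective. The trace is zero on $\sEnd_{\leq -1}(E)$, so the summand vanishes. The unobstructed locus is open, invariant and contains $Z_\nu$, so it is all of $\CF_\nu^\circ$. \\

\noindent Finally, the points of $\CM_{n,d}$ fixed by $\BC^*$ are the stable graded Higgs bundles, and their type is locally constant. So $Z_\nu$ is a union of components of the fixed locus. Let $\hbar$ be the equivariant parameter. The class $\nch(E)$ has a natural equivariant lift. By Markman's theorem and Leray--Hirsch, its K\"unneth components generate $H^*_{\BC^*}(\CM_{n,d})$ over $\BQ[\hbar]$. By the localization theorem, their restrictions generate $H^*(Z_\nu)[\hbar^{\pm 1}]$ over $\BQ[\hbar^{\pm 1}]$. On $Z_\nu$, the lift is:
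$$
\sum_{i=1}^k \ch(Q_i) \exp \left( a_i \hbar - \frac {c_1(E_p) + d\eta}n \right)
$$
for certain rational numbers $a_i$. Its K\"unneth components are polynomials in $\hbar$ with tautological coefficients. Setting $\hbar=1$, we conclude that every class in $H^*(Z_\nu) = H^*(\CF_\nu^\circ)$ is tautological.
\end{proof}

\begin{thebibliography}{XXXXX}

\bibitem{AGP} Andersen J., Gukov S., Pei D. {\em The Verlinde formula for Higgs bundles}, arXiv:1608.01761

\bibitem{BF} Behrend K., Fantechi B. {\em The intrinsic normal cone}, Invent. Math. 128 (1997)

\bibitem{BR} Biswas I., Ramanan S. {\em An infinitesimal study of the moduli of Hitchin pairs}, J. London Math. Soc. 49 (1994)

\bibitem{CKL} Chang H.-L., Kiem Y.-H., Li J. {\em Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017)

\bibitem{dCHM} de Cataldo M., Heinloth J., Migliorini L. {\em A support theorem for the Hitchin fibration: the case of $GL_n$ and $K_C$}, J. Reine Angew. Math. 780 (2021)

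\bibitem{dCMSZ} de Cataldo M., Maulik D., Shen J., Zhang S. {\em Cohomology of the moduli of Higgs bundles on a curve via positive characteristic methods}, arXiv:2105.03043

\bibitem{EK} Earl R., Kirwan F. {\em Complete sets of relations in the cohomology rings of moduli spaces of holomorphic bundles and parabolic bundles over a Riemann surface}, Proc. London Math. Soc. 89 (2004)

\bibitem{FO} Feigin B., Odesskii A. {\em Quantized moduli spaces of the bundles on the elliptic curve and their applications}, NATO Sci. Ser. II Math. Phys. Chem. 35, Kluwer, 2001

\bibitem{GHS} Garc\'ia-Prada O., Heinloth J., Schmitt A. {\em On the motives of moduli of chains and Higgs bundles}, J. Eur. Math. Soc. 16 (2014)

\bibitem{GP} Graber T., Pandharipande R. {\em Localization of virtual classes}, Invent. Math. 135 (1999)

\bibitem{GHH} Gulbrandsen M., Halle L., Hulek K. {\em A relative Hilbert--Mumford criterion}, Manuscripta Math. 148 (2015)

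\bibitem{HL} Halpern-Leistner D. {\em The equivariant Verlinde formula on the moduli of Higgs bundles}, arXiv:1608.01754

\bibitem{HMMS} Hausel T., Mellit A., Minets A., Schiffmann O. {\em $P=W$ via $\mathcal{H}_2$}, arXiv:2209.05429

\bibitem{HP} Hausel T., Proudfoot N. {\em Abelianization for hyperk\"ahler quotients}, Topology 44 (2005)

\bibitem{HT} Hausel T., Thaddeus M. {\em Relations in the cohomology ring of the moduli space of rank 2 Higgs bundles}, J. Amer. Math. Soc. 16 (2003)

\bibitem{Hi} Hitchin N. {\em The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987)

\bibitem{JK} Jeffrey L., Kirwan F. {\em Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface}, Ann. of Math. 148 (1998)

\bibitem{J} Joyce D. {\em Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694

\bibitem{Ma} Markman E. {\em Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002)

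\bibitem{MS} Maulik D., Shen J. {\em The $P=W$ conjecture for $GL_n$}, Ann. of Math. 200 (2024)

\bibitem{Me1} Mellit A. {\em Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures)}, Invent. Math. 221 (2020)

\bibitem{Me2} Mellit A. {\em Cell decompositions of character varieties}, arXiv:1905.10685

\bibitem{Me3} Mellit A. {\em Cohomology rings of character varieties}, arXiv:2507.12454

\bibitem{Mo} Mochizuki T. {\em Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009

\bibitem{Ne} Negu\c{t} A. {\em Quantum toroidal and shuffle algebras}, Adv. Math. 372 (2020)

\bibitem{Ni} Nitsure N. {\em Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991)

\bibitem{SS} Sala F., Schiffmann O. {\em Cohomological Hall algebra of Higgs sheaves on a curve}, arXiv:1801.03482

\bibitem{Sch} Schiffmann O. {\em Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016)

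\bibitem{SV} Schiffmann O., Vasserot E. {\em On the pure part of the cohomology of character varieties}, arXiv:2611.18560

\bibitem{Si1} Simpson C. {\em Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994)

\bibitem{Si2} Simpson C. {\em Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. 522 (2010)

\bibitem{Th} Thaddeus M. {\em Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996)

\end{thebibliography}

\end{document}
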